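\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{corintro}{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ens}{\mathrm{FS}^{ens}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Quasi-isometries of $\Out(F_3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Out(F_3)$ is quasi-isometrically rigid. Every quasi-isometry of $\Out(F_3)$ is at bounded distance from a left translation, and every finitely generated group quasi-isometric to $\Out(F_3)$ maps with finite kernel onto a finite-index subgroup of $\Out(F_3)$. This settles the first case of the quasi-isometric rigidity problem for $\Out(F_N)$ with $N\ge 3$. The main step is to show that every quasi-isometrically embedded copy of $\Sol$ in $\Out(F_3)$ stays close to a coset of the stabilizer of a free splitting.
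\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The outer automorphism group $\Out(F_N)$ of a free group is usually studied alongside $\mathrm{SL}_n(\Z)$ and the mapping class group of a surface. These two models are rigid in a strong geometric sense. Eskin \cite{Esk} proved that for $n\ge 3$, every quasi-isometry of $\mathrm{SL}_n(\Z)$ is at bounded distance from a commensuration. Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham} proved that every quasi-isometry of the extended mapping class group of a closed surface of genus at least $3$ is at bounded distance from a left translation; see \cite{Bow,BHS} for later proofs.

For $\Out(F_N)$ with $N\ge 3$, the algebraic consequences of such a theorem are known. All automorphisms are inner \cite{Khr,BV00}. The group is its own abstract commensurator, by Farb and Handel \cite{FH} when $N\ge 4$, and by Horbez and Wade \cite{HW} for all $N\ge 3$. Guirardel and Horbez \cite{GH} went on to prove rigidity for measure equivalence, and deduced that automorphisms of Cayley graphs of $\Out(F_N)$ are close to translations. They describe the question for quasi-isometries as wide open. One obstacle is that the word metric has no known distance formula. Another is that the Dehn function is exponential \cite{HV,BV95,BV12}, so that the group is neither coarse median nor hierarchically hyperbolic.

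We answer the question in rank three. An \emph{$L$-quasi-isometric embedding} is a map whose multiplicative and additive constants are at most $L$. It is an \emph{$L$-quasi-isometry} if its image is also $L$-dense. Fix a left-invariant word metric on $\Out(F_3)$.

\begin{thmone}
For every $L\ge 1$ there exists $D\geq 0$ with the following property. For every $L$-quasi-isometry $f$ of $\Out(F_3)$, there is $g\in\Out(F_3)$ such that $d(f(h),gh)\le D$ for all $h\in\Out(F_3)$. No other left translation is at finite distance from $f$.
\end{thmone}

\begin{corintro}
Let $\Lambda$ be a finitely generated group quasi-isometric to $\Out(F_3)$. Then there is a homomorphism $\Lambda\to\Out(F_3)$ whose kernel is finite and whose image has finite index.
\end{corintro}

Theorem~1 comes from the following statement about the three-dimensional geometry $\Sol$. Write $F_3=\langle a,b,c\rangle$, and let $S$ be the free splitting given by the HNN extension $\langle a,b\rangle\ast$ with stable letter $c$.

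\begin{thmtwo}
For every $L\ge 1$ there exists $D\geq 0$ such that the image of every $L$-quasi-isometric embedding $\Sol\to\Out(F_3)$ lies in the $D$-neighbourhood of a left coset of $\Stab(S)$.
\end{thmtwo}

Some comments are in order. Commensurations are quasi-isometries, and two commensurations at finite distance agree on a finite-index subgroup. So Theorem~1 recovers the computation in \cite{HW} of the abstract commensurator of $\Out(F_3)$. Three is the smallest possible rank, as $\Out(F_2)$ is virtually free. We do \emph{not} prove rigidity for $N\ge 4$. Sections~\ref{sec:blueprint} to~\ref{sec:cycles} apply in every rank, but Proposition~\ref{prop:intersection} fails in higher rank, where two nonseparating free splittings can share a nonabelian group of twists.

\paragraph*{Strategy of proof.} Following \cite{HW}, we aim to produce an automorphism of the edgewise nonseparating free splitting graph $\ens$, which is shown there to be rigid. Horbez and Wade recognize $\Stab(S)$ algebraically, through its normal subgroup $F_2\times F_2$ of twists. We use a geometric feature of the same subgroup. An exponentially growing automorphism of $F_2$ stretches a line in the first factor and shrinks a line in the second, and this sweeps out a copy of $\Sol$ in $\Stab(S)$. Theorem~2 shows that a quasi-isometry sends it close to the stabilizer of another splitting.

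The proof of Theorem~2 takes place in the spine $K$ of Outer space. In rank three this has the same dimension as $\Sol$, so a copy of $\Sol$ determines a cycle of top dimension. We define a map $\Phi$ on the vertices of $K$ which performs one surgery towards a chosen sphere. It has three properties.
\begin{itemize}
\item Trajectories of $\Phi$ that start close together fellow travel, up to reparametrization.
\item A trajectory that starts at distance $r$ from its target splits into $O(r)$ pieces, along each of which some sphere is constantly present.
\item Trajectories can be extended backwards forever inside any cycle of top dimension.
\end{itemize}
By the third property, our copy of $\Sol$ is filled by disjoint trajectories. By the first, most of them are nearly horizontal, because vertical lines in $\Sol$ do not fellow travel. Horizontal paths are exponentially distorted, so the second property attaches a sphere to most points of $\Sol$. Finally, the stabilizers of two distinct nonseparating spheres have a coarse intersection of at most cubic growth. This forces all these spheres to be the same.

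Several ingredients have earlier sources. Surgery of sphere systems is due to Hatcher \cite{Hat}. The fellow travelling of surgery paths and the exponential bound on intersection numbers go back to Hatcher and Vogtmann \cite{HV}. Performing surgeries in a fixed order is close to the dismantling of Hensel, Osajda and Przytycki \cite{HOP}. The third property is modelled on the geodesic extension property used by Bestvina, Kleiner and Sageev \cite{BKS} for cycles in $\mathrm{CAT}(0)$ complexes. Twists distorted by an automorphism of $F_2$ are the known source of the exponential Dehn function \cite{BV95,BV12}, and our use of boxes in $\Sol$ is inspired by Eskin, Fisher and Whyte \cite{EFW}.

\paragraph*{Organization of the paper.} Section~\ref{sec:blueprint} reduces quasi-isometric rigidity to the construction of graph automorphisms, and Section~\ref{sec:background} contains background. The three properties of $\Phi$ are proved in Sections~\ref{sec:surgery} and~\ref{sec:cycles}. Section~\ref{sec:intersections} describes common stabilizers in rank three. We prove Theorem~2 in Section~\ref{sec:sol}, apply it to quasi-isometries in Section~\ref{sec:vertices}, and conclude in Section~\ref{sec:conclusion}.

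\section{Quasi-isometries and complexes}\label{sec:blueprint}

\emph{This section records the standard argument by which the rigidity of a graph yields quasi-isometric rigidity.}

\medskip
Let $G$ be a group acting properly and cocompactly on a connected, locally finite graph, whose vertex set is denoted by $K$. We write $\cN_r(Y)$ for the closed $r$-neighbourhood of $Y\subseteq K$. A \emph{pattern} is a family of nonempty subsets $K_s\subseteq K$, indexed by a $G$-set, such that $gK_s=K_{gs}$ for all $g$ and $s$, and every vertex lies in only finitely many $K_s$.

\begin{lemma}\label{lem:coarse}
Fix $r\ge 0$ and $k\ge 1$. There are only finitely many $G$-orbits of tuples $(s_1,\dots,s_k)$ for which $\bigcap_i\cN_r(K_{s_i})$ is nonempty. For each tuple, this intersection is a finite union of orbits of $\bigcap_i\Stab(s_i)$.
\end{lemma}

\begin{proof}
Both claims follow from the fact that there are finitely many $G$-orbits of tuples $(v,s_1,\dots,s_k)$ with $v\in\bigcap_i\cN_r(K_{s_i})$.
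\end{proof}

\begin{proposition}\label{prop:blueprint}
Let $(K_s)$ be a pattern indexed by the vertices of a simple graph $\mathcal G$ on which $G$ acts. Assume that
\begin{enumerate}
\item the map $G\to\Aut(\mathcal G)$ is an isomorphism,
\item if $s\ne s'$, then $K_s$ is not contained in a bounded neighbourhood of $K_{s'}$,
\item there are vertices $s_1,\dots,s_k$ of $\mathcal G$ whose common stabilizer is finite,
\item for every $L$ there is $C$ such that for every $L$-quasi-isometry $f$ of $K$, there is $f_*\in\Aut(\mathcal G)$ with $f(K_s)\subseteq\cN_C(K_{f_*s})$ for all $s$.
\end{enumerate}
Then every $L$-quasi-isometry of $K$ is within distance $D(L)$ of an element of $G$, and distinct elements of $G$ are at infinite distance as maps of $K$.
\end{proposition}

\begin{proof}
After composing $f$ with an element of $G$, we may assume that $f_*$ is the identity. Choose $r$ such that the translates of $\bigcap_i\cN_r(K_{s_i})$ cover $K$, and let $r'=Lr+L+C$. For every $v\in K$, the points $v$ and $f(v)$ lie in a common translate of $\bigcap_i\cN_{r'}(K_{s_i})$. This set is finite by Lemma~\ref{lem:coarse}, so its diameter bounds $d(v,f(v))$.

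An element of $G$ with bounded displacement on $K$ fixes every vertex of $\mathcal G$ by the second hypothesis, so it is trivial by the first.
\end{proof}

\section{Background on $\Out(F_N)$}\label{sec:background}

\emph{We describe free splittings by partitions of the boundary of $F_N$, and recall the two complexes that we need.}

\subsection{Spheres and systems}

Let $N\ge 3$. Two clopen subsets $V,W$ of $\partial F_N$ \emph{cross} if each of $V,V^c$ meets each of $W,W^c$. Otherwise they are \emph{nested}. A \emph{half-space} is a nonempty proper clopen set $V$ that is nested with all its $F_N$-translates. The associated \emph{sphere} is the collection of all translates of $V$ and $V^c$. If $g\neq 1$, then $gV$ is neither $V$ nor $V^c$, since $g$ acts with north--south dynamics.

Given spheres $s,s'$ with half-spaces $V,V'$, their \emph{intersection number} $i(s,s')$ is the number of $g\in F_N$ such that $gV$ crosses $V'$. It is finite and symmetric. We say that $s$ \emph{crosses} $s'$ if it is positive. A \emph{system} is a nonempty finite set $v$ of spheres, no two of which cross. We put $i(v,s')=\sum_{s\in v}i(s,s')$.

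We use the following standard dictionary; see \cite{SS,Gad}. Spheres correspond to one-edge free splittings of $F_N$, and systems correspond to free splittings. The oriented edges of the tree $T_v$ of a system $v$ are the half-spaces of $v$, and deleting spheres from $v$ collapses the corresponding edges. Vertices of $T_v$ with trivial stabilizer have valence at least three, and $v$ has at most $3N-3$ elements. A nontrivial element of $F_N$ is elliptic in $T_v$ if and only if no half-space of $v$ separates its two fixed points in $\partial F_N$.

The system $v$ is \emph{simple} if $F_N$ acts freely on $T_v$. In that case $\partial T_v=\partial F_N$, and a half-space is the set of ends that lie beyond an oriented edge. A sphere $s$ is \emph{nonseparating} if $T_{\{s\}}/F_N$ is a loop. Nonseparating spheres form a single infinite $\Out(F_N)$-orbit, and such a sphere is determined by the conjugacy class of its vertex groups.

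\subsection{The spine of Outer space}

The \emph{spine} $K$ is the order complex of the set of simple systems, ordered by inclusion. It is contractible and locally finite, and $\Out(F_N)$ acts on it properly and cocompactly \cite{CV,Hat}. A simple system has between $N$ and $3N-3$ elements, so $K$ has dimension $2N-3$. We also write $K$ for the vertex set, and measure distances in the $1$-skeleton. Any orbit map $\Out(F_N)\to K$ is a quasi-isometry.

For a sphere $s$, let $K_s$ be the set of simple systems that contain $s$. These sets form a pattern. By Lemma~\ref{lem:coarse}, $K_s$ is a finite union of orbits of $\Stab(s)$.

\begin{lemma}\label{lem:exp}
For every $v\in K$ and every sphere $\sigma$, we have $i(v,\sigma)+1\le(3N+1)^{d(v,K_\sigma)}$.
\end{lemma}

\begin{proof}
As $i(\cdot,\sigma)$ vanishes on $K_\sigma$, it suffices to show that $i(w,\sigma)+1\le(3N+1)(i(v,\sigma)+1)$ whenever $v\subseteq w$ are simple. Let $U$ be a half-space of $\sigma$. If $W_1\subseteq W\subseteq W_2$ and both $W_1$ and $W_2$ cross $U$, then so does $W$. Hence the $i(w,\sigma)$ edges of $T_w$ that cross $U$ form a subtree. Removing from it the $i(v,\sigma)$ edges that come from $v$ leaves $i(v,\sigma)+1$ components. Each has at most $3N$ edges, because $w\setminus v$ is a forest in $T_w/F_N$.
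\end{proof}

\subsection{The graph $\ens$}

Two nonseparating spheres are \emph{rose-compatible} if they form a system whose quotient graph is a rose with two petals. The graph $\ens$ has the nonseparating spheres as vertices, and its edges join rose-compatible spheres. The next theorem builds on work of Bridson--Vogtmann \cite{BV01} and Pandit \cite{Pan}.

\begin{theorem}[{Horbez--Wade \cite[Theorem~3.5]{HW}}]\label{thm:ens}
For $N\ge 3$, the group $\Out(F_N)$ maps isomorphically onto $\Aut(\ens)$.
\end{theorem}

\section{The surgery map}\label{sec:surgery}

\emph{We construct a map that performs one surgery towards a given sphere. The surgery applied to a sphere will not depend on the system that contains it.}

\medskip
Fix a sphere $\sigma$, a half-space $U_1$ of $\sigma$, and its complement $U_2$. Choose a dense sequence $(\xi_j)$ in $\partial F_N$, and for a clopen set $V$ put $\nu(V)=\sum_{\xi_j\in V}3^{-j}$. The function $\nu$ is injective and strictly increasing.

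Let $s$ be a sphere that crosses $\sigma$. Among the finitely many half-spaces of $s$ that cross $U_1$, let $V(s)$ be the one that minimizes $\nu$. In a finite set of spheres, at least one of which crosses $\sigma$, the \emph{first} sphere is the one that minimizes $\nu(V(s))$ among those that cross $\sigma$.

\begin{lemma}\label{lem:surgery}
Let $v$ be a system that crosses $\sigma$, and let $s$ be its first sphere. Then $V_1=V(s)\cap U_1$ and $V_2=V(s)\cap U_2$ are half-spaces. Denoting their spheres by $s_1$ and $s_2$, the set $v\cup\{s_1,s_2\}$ is a system, and
\[ i(s_1,\sigma)+i(s_2,\sigma)<i(s,\sigma). \]
\end{lemma}

\begin{proof}
Write $V=V(s)$. Let $W\subsetneq V$ be a half-space of $v$. Then $W$ does not cross $U_1$, by minimality of $\nu(V)$, while $W^c\supseteq V^c$ meets both $U_1$ and $U_2$. Therefore
\begin{equation}\label{eq:inner}
\text{every half-space $W\subsetneq V$ of $v$ is contained in $V_1$ or in $V_2$.}
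\end{equation}
Up to taking its complement, any half-space of $v$ contains $V$ or is strictly contained in $V$. So it is nested with $V_1$ and $V_2$.

Next we show that $V_j$ and $gV_k$ are nested for all $j,k$ and all $g\ne 1$. This is clear if $V\cap gV=\emptyset$, and it follows from \eqref{eq:inner} if one of $V$ and $gV$ contains the other. In the remaining case $V\cup gV=\partial F_N$. By \eqref{eq:inner}, there are indices $j,k$ with $gV^c\subseteq V_j$ and $V^c\subseteq gV_k$. Let $j',k'$ be the opposite indices. As $V^c$ meets both $U_1$ and $U_2$, the sets $U_j\cap gU_k$, $U_{j'}\cap gU_k$ and $U_j\cap gU_{k'}$ are nonempty. Since $U_1$ and $gU_1$ are nested, $U_{j'}\cap gU_{k'}$ is empty. Also $V_{j'}\subseteq gV$, so $V_{j'}\subseteq gV_k$. It follows that $V_j^c=V^c\cup V_{j'}\subseteq gV_k$. Thus both $V_{j'}$ and $V_j^c$ are contained in $gV_k$ and disjoint from $gV_{k'}$, as required.

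Finally, $U_1$ crosses $V$, but it crosses neither $V_1$ nor $V_2$. If $g\ne 1$, then one of the sets $W\in\{gU_1,gU_2\}$ is contained in some $U_j$. Then $W$ does not cross $V_{j'}$. If it crosses $V_j$, then it crosses $V$: indeed $W\cap V=W\cap V_j$ and $W\cap V^c=W\cap V_j^c$, while $W^c$ contains $U_{j'}$. This gives the inequality.
\end{proof}

We call $s_1$ and $s_2$ the \emph{children} of $s$. They depend only on $s$, they differ from $s$, and they may coincide. With the notation of the lemma, we define
\[ \Phi(v)=(v\cup\{s_1,s_2\})\setminus\{s\}. \]
Then $i(\Phi(v),\sigma)<i(v,\sigma)$. Since $V(s)=V_1\cup V_2$, we also have:
\begin{equation}\label{eq:elliptic}
\text{every element of $F_N$ that is elliptic in $T_{\Phi(v)}$ is elliptic in $T_v$.}
\end{equation}
In particular, if $v$ is simple then so is $\Phi(v)$, and $d(v,\Phi(v))\le 2$.

A \emph{surgery segment} is a sequence $v,\Phi(v),\dots,\Phi^k(v)$ of simple systems, all of which cross $\sigma$ except possibly the last. Its terms are pairwise distinct.

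\begin{lemma}\label{lem:fellow}
If the initial terms of two surgery segments are at distance at most $r$, then one of the segments is contained in the $r$-neighbourhood of the other.
\end{lemma}

\begin{proof}
Join the initial terms by a path $v_0,\dots,v_l$ in $K$, with $l\le r$. Let $s$ be the first sphere of $v_0\cup\dots\cup v_l$. Replace $v_j$ by $\Phi(v_j)$ if $s\in v_j$, and leave it unchanged otherwise. This operation preserves inclusions: if $v\subseteq w$ and $s$ belongs only to $w$, then $v\subseteq w\setminus\{s\}\subseteq\Phi(w)$, and the other cases are clear. So consecutive systems remain equal or adjacent.

Repeat the operation. It decreases $\sum_j i(v_j,\sigma)$, and each end of the path moves along its own trajectory by at most one step at a time. Stop as soon as one end reaches the last term of its segment. Every term of that segment is then within distance $r$ of a term of the other.
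\end{proof}

\begin{lemma}\label{lem:pieces}
A surgery segment whose initial term $v$ crosses $\sigma$ can be cut into at most $2+\log_2 i(v,\sigma)$ subsegments, each of which is contained in $K_e$ for some sphere $e$. If $N=3$, these spheres can be chosen nonseparating.
\end{lemma}

\begin{proof}
Write $v_j=\Phi^j(v)$. Let $n_0=0$, and let $n_{k+1}$ be the least index, if there is one, such that $v_{n_k},\dots,v_{n_{k+1}}$ have no sphere in common.

Give each sphere of $v$ the weight $1$. When a sphere is removed, add its weight to that of each of its two children (twice if they coincide), a new sphere starting from weight $0$. By Lemma~\ref{lem:surgery}, the weighted sum of the intersection numbers with $\sigma$ never increases. On the other hand, the total weight increases at each step by the weight of the removed sphere.

Suppose that $n_{k+1}$ exists. Then every sphere of $v_{n_k}$ is removed between times $n_k$ and $n_{k+1}$, so the total weight at least doubles in that interval. Moreover every sphere of $v_{n_k}$ crosses $\sigma$, so the total weight at time $n_k$ is at most $i(v,\sigma)$. Hence $2^k\le i(v,\sigma)$, which gives the bound.

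If $N=3$, a separating sphere has the form $A\ast\Z$ with $A$ of rank two. In the quotient graph of any simple system containing it, the side of rank one is a single loop. So that system also contains the nonseparating sphere with vertex group $A$.
\end{proof}

\section{Cycles of top dimension}\label{sec:cycles}

\emph{We show that surgery segments can be extended backwards inside any cycle of top dimension in the spine.}

\medskip
Let $d=2N-3$. A $d$-simplex of $K$ is a chain $v_0\subset\dots\subset v_d$ in which $v_j$ has $N+j$ spheres. We call $v_0$ its \emph{bottom} and $v_d$ its \emph{top}. The graph $T_{v_0}/F_N$ is a rose, the graph $T_{v_d}/F_N$ is trivalent, and $v_d$ is a maximal system. A \emph{top cycle} is a possibly infinite set $z$ of $d$-simplices such that every $(d-1)$-simplex is a face of an even number of them.

\begin{proposition}\label{prop:backward}
Let $z$ be a top cycle, let $\cX$ be the set of tops of its simplices, and let
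\[ \cZ=\{\Phi(w)\mid w\in\cX,\ w\text{ crosses }\sigma\}. \]
Then every $w\in\cX$ that crosses $\sigma$ is adjacent to $\Phi(w)$. For every $k\ge 1$, the set $\cZ$ is a disjoint union of surgery segments with exactly $k$ terms each.
\end{proposition}

\begin{proof}
Let $w\in\cX$ cross $\sigma$, and let $s$ be its first sphere. As $w$ is maximal, it contains the children $s_1,s_2$ of $s$. So $\Phi(w)=w\setminus\{s\}$, which is adjacent to $w$. The half-spaces $V(s)^c,V_1,V_2$ partition the boundary of the trivalent tree $T_w$, so they are the three directions at a vertex. Let $p$ be the image of this vertex in $T_w/F_N$. The edges at $p$ are $s$, $s_1$ and $s_2$.

Take a simplex $v_0\subset\dots\subset v_d=w$ of $z$. For $0<j<d$, the face that omits $v_j$ lies in exactly two $d$-simplices, which differ by the order in which two spheres are added. Both must belong to $z$. Hence every ordering of $w\setminus v_0$ gives a simplex of $z$.

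We claim that the simplex can be chosen so that one of $s_1,s_2$ is not in $v_0$. Suppose that both are in $v_0$. The set $w\setminus v_0$ is a maximal tree of $T_w/F_N$, so it contains $s$, and $p$ is one of its leaves. Reorder so that $v_1=v_0\cup\{s\}$. The graph $T_{v_1}/F_N$ has two vertices, one of which is $p$. The face that omits $v_0$ lies in another simplex of $z$. The bottom of that simplex is obtained from $v_1$ by deleting an edge other than $s$ that joins the two vertices. This edge is $s_1$ or $s_2$, which proves the claim.

Say $s_1\notin v_0$, and reorder so that $v_{d-1}=w\setminus\{s_1\}$. The face that omits $w$ lies in another simplex of $z$, with top $w'=v_{d-1}\cup\{s'\}$. The sphere $s'$ crosses $s_1$, since $w$ is maximal. The first sphere of $w'$ is either $s$ or $s'$. It is not $s$, for then $s_1$ would not cross $w'$, by Lemma~\ref{lem:surgery}. So it is $s'$, and therefore
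\[ \Phi(w')=w'\setminus\{s'\}=w\setminus\{s_1\},\qquad \Phi(\Phi(w'))=w\setminus\{s\}=\Phi(w). \]

We have shown that every element of $\cZ$ has a $\Phi$-preimage in $\cZ$. Choosing one defines an injective map $\Psi:\cZ\to\cZ$ which strictly increases $i(\cdot,\sigma)$. Thus $\cZ$ is the disjoint union of the infinite sequences $v,\Psi(v),\Psi^2(v),\dots$ with $v\in\cZ\setminus\Psi(\cZ)$. Cut each of them into consecutive pieces of $k$ terms, and read each piece backwards.
\end{proof}

\section{Common stabilizers in rank three}\label{sec:intersections}

\emph{From now on $N=3$. We show that distinct sets $K_e$ have small coarse intersections, and that the size of these intersections detects the edges of $\ens$.}

\medskip
The \emph{growth} of a subset $Y\subseteq K$ is the function whose value at $R\ge 1$ is the largest cardinality of a subset of $Y$ of diameter at most $R$.

\begin{proposition}\label{prop:intersection}
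For every $r\ge 0$ there is $C$ such that, for any two distinct nonseparating spheres $e$ and $e'$, the set $\cN_r(K_e)\cap\cN_r(K_{e'})$ has growth at most $CR^3$. If $e$ and $e'$ are rose-compatible, its growth is bounded below by a positive multiple of $R^3$. Otherwise its growth is at most $CR^2$.
\end{proposition}

\begin{proof}
Let $H=\Stab(e)\cap\Stab(e')$. Abelian subgroups of $\Out(F_N)$ are undistorted \cite[Theorem~7.1]{Wig}; see also \cite{Ali}. By Lemma~\ref{lem:coarse}, it is therefore enough to show that $H$ is virtually $\Z^k$ with $k\le 3$, and that $k=3$ exactly when $e$ and $e'$ are rose-compatible.

Take $\sigma=e$, and apply $\Phi$ to the system $\{e'\}$ until the result no longer crosses $e$. Adding $e$ gives a system $v$. There are at most $i(e',e)$ steps, and finitely many possibilities at each step. So only finitely many systems $v$ arise as the auxiliary choices of Section~\ref{sec:surgery} vary. The group $H$ permutes them, so a finite-index subgroup $H_0$ of $H$ fixes $v$.

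We claim that the vertex groups of $T_v$ are trivial or cyclic. Otherwise one of them is a free factor $A$ of rank two. It is elliptic in $e$, and by \eqref{eq:elliptic} it is elliptic in $e'$. So $A$ is a vertex group of both spheres, and $e=e'$, a contradiction.

By \cite[Sections~2 and~3]{Lev}, the group of twists of $T_v$ now has finite index in $\Stab(v)$. It is free abelian of rank $\sum(\val(p)-1)$, where $p$ ranges over the vertices of $T_v/F_3$ with nontrivial group. Suppose that there are $m$ such vertices. An Euler characteristic count shows that the sum of $\val(p)-2$ over all vertices is $4-2m$. So the rank equals
\[ 4-m-\sum_{G_p=\{1\}}(\val(p)-2). \]
It is $0$ if $m=0$. In all cases it is at most $3$, with equality exactly when $T_v/F_3$ is a rose with two petals.

If $e$ and $e'$ are rose-compatible, then $v=\{e,e'\}$ and $k=3$. Conversely, if $k=3$, then $v$ is a rose with two petals and $H_0$ has finite index in $\Stab(v)$. By \cite[Lemma~7.6]{HW}, when all vertex groups of a free splitting are nontrivial, a finite-index subgroup of its stabilizer fixes no free splitting other than its collapses. Hence $v=\{e,e'\}$.
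\end{proof}

\section{Copies of $\Sol$}\label{sec:sol}

\emph{In this section we prove Theorem~2. We first attach a sphere to most points of each large horizontal square, and then show that this sphere is constant.}

\medskip
Let $\lambda=(3+\sqrt5)/2$. We take $\Sol$ to be $\R^3$ with the metric
\[ \lambda^{2t}dx^2+\lambda^{-2t}dy^2+dt^2, \]
and call $t$ the \emph{height}. The volume is Lebesgue measure. The isometries
\[ (x,y,t)\mapsto(x_0+\lambda^{-t_0}x,\ y_0+\lambda^{t_0}y,\ t_0+t) \]
act transitively and contain a cocompact lattice. The map $(x,y,t)\mapsto(y,x,-t)$ is also an isometry. Horizontal segments and rectangles will have sides parallel to the axes, and their side lengths are measured in the Euclidean metric induced on their horizontal plane.

We use two elementary estimates. First, if $d(p,q)\le r$, then integrating along a geodesic gives
\begin{equation}\label{eq:sol}
|t(p)-t(q)|\le r,\qquad |x(p)-x(q)|\le\lambda^{2r-t(p)},\qquad |y(p)-y(q)|\le\lambda^{2r+t(p)}.
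\end{equation}
Second, a horizontal square of side $R\ge 1$ has diameter at most $4\log_\lambda R+2$: go down to change $x$, and go up to change $y$.

The following statement implies Theorem~2, since $K_{gS}$ is at uniformly bounded Hausdorff distance from the image of $g\,\Stab(S)$ under an orbit map.

\begin{theorem}\label{thm:sol}
For every $L$ there is $D$ such that the image of every $L$-quasi-isometric embedding $\phi:\Sol\to K$ is contained in $\cN_D(K_e)$ for some nonseparating sphere $e$.
\end{theorem}

Fix such a map $\phi$, with values in the vertex set. All constants in this section depend only on $L$ unless stated otherwise, and the letter $C$ may change from line to line. The letters $e,e'$ denote nonseparating spheres.

\subsection{The cycle and its good points}

\begin{lemma}\label{lem:segment}
For every $r$ there is $\ell=\ell(r,L)$ such that, whenever $e\ne e'$, no horizontal segment of length $\ell$ is mapped by $\phi$ into $\cN_r(K_e)\cap\cN_r(K_{e'})$.
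\end{lemma}

\begin{proof}
The preimage of a vertex has diameter at most $L^2$. By \eqref{eq:sol}, it meets a horizontal line in a subset of a segment of bounded length. So the image of a segment of length $\ell\geq 2$ has at least $\ell/C$ vertices, while its diameter is at most $C\log\ell$. For large $\ell$, this is excluded by Proposition~\ref{prop:intersection}.
\end{proof}

The next lemma is a standard piece of coarse topology; compare \cite{KK,BKS}.

\begin{lemma}\label{lem:cycle}
There is a top cycle $z$ in $K$ whose set $\cX$ of tops is within Hausdorff distance $C_0$ of $\phi(\Sol)$.
\end{lemma}

\begin{proof}
Triangulate $\Sol$ invariantly under a cocompact lattice, and use coefficients in $\Z/2\Z$. Both $\Sol$ and $K$ are contractible complexes with proper cocompact group actions. So in either of them, a reduced cycle of diameter at most $r$ bounds a chain within a distance depending only on $r$. By induction on skeleta, $\phi$ extends to a chain map $\phi_\#$ that sends each simplex to a chain supported near the images of its vertices.

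Let $[\Sol]$ be the sum of all $3$-simplices, and let $z=\phi_\#[\Sol]$. This sum is locally finite. As $\dim K=3$, it is a top cycle, and it lies near $\phi(\Sol)$.

In the same way, a coarse inverse of $\phi$ extends to a chain map $\chi_\#$, defined on a bounded neighbourhood of $\phi(\Sol)$ that contains the image of $\phi_\#$. The composition $\chi_\#\phi_\#$ is homotopic to the identity through a chain homotopy of bounded displacement. There are no $4$-chains in $\Sol$, so $\chi_\#z=[\Sol]$. Thus every $3$-simplex of $\Sol$ occurs in the image under $\chi_\#$ of a simplex of $z$. It follows that every point of $\phi(\Sol)$ is near $\cX$.
\end{proof}

Fix $z$. Let $C_1=C_0+1$ and $r_0=\ell(C_1,L)+2$. A point $p\in\Sol$ is \emph{$e$-good} if $\phi$ maps the open ball $B(p,r_0)$ into $\cN_{C_1}(K_e)$. It is \emph{good} if it is $e$-good for some $e$. The set of $e$-good points is closed. By Lemma~\ref{lem:segment},
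\begin{equation}\label{eq:adjacent}
\text{if $p$ is $e$-good, $p'$ is $e'$-good and $d(p,p')\le 1$, then $e=e'$.}
\end{equation}

\subsection{Most points are good}

\begin{proposition}\label{prop:most}
There are $\delta>0$ and $R_0$ such that in every horizontal square of side $R\ge R_0$, the points that are not good have area at most $R^{2-\delta}$.
\end{proposition}

\begin{proof}
After precomposing $\phi$ with an isometry, we may assume that the square is $Q=[0,R]^2\times\{0\}$.

For any sphere $\sigma$, the set $\cZ$ of Proposition~\ref{prop:backward} lies in the $C_1$-neighbourhood of $\phi(\Sol)$. To each $w\in\cZ$ we assign a \emph{position} $\pi(w)\in\Sol$ with $d(\phi(\pi(w)),w)\le C_1$, and we speak of the coordinates of $w$ to mean those of its position. The map $\pi$ is a quasi-isometric embedding with uniform constants. In particular, a unit ball contains the positions of at most $C$ elements of $\cZ$. Also, consecutive terms of a surgery segment in $\cZ$ have positions at distance at most some constant $C_2$.

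\medskip\noindent\textbf{Parameters.} Let $n$ be a large integer. Call a \emph{tile} a set of the form
\[ [x_0,x_0+\lambda^{-t_0}n^6]\times[y_0,y_0+\lambda^{t_0}n^6]\times[t_0,t_0+1]. \]
A tile has volume $n^{12}$ and diameter at most $C\log n$. By Lemma~\ref{lem:fellow}, there is a constant $C_3\geq 1$, independent of $n$ and $\sigma$, with the following property.
\begin{itemize}
\item[$(*)$] If two surgery segments in $\cZ$ start in the same tile, then the last term of one of them is positioned within distance $C_3\log n$ of a term of the other.
\end{itemize}
Put $h=2C_3\log n$, and let $\kappa$ be the constant for which $n^\kappa=n^7\lambda^{2h}$. We now take $n=\lfloor R^{1/\kappa}\rfloor$, which is large when $R$ is large. Let
\[ \Omega=[-R,2R]^2\times[-2h,2h]. \]
This box has diameter at most $C\log n$. It is covered by at most $ChR^2/n^{12}$ tiles, and it contains the positions of at most $ChR^2$ elements of $\cZ$.

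The function $d(\cdot,K_S)$ on $K$ is $1$-Lipschitz. It is unbounded, because $S$ has an infinite orbit and only finitely many $K_s$ meet a given ball. By cocompactness, we can therefore choose $\sigma$ so that
\[ C_1<d(\phi(p),K_\sigma)\le C\log n\qquad\text{for all }p\in\Omega. \]
A vertex that does not cross $\sigma$ is within distance $1$ of $K_\sigma$. So every element of $\cX$ within distance $C_0$ of $\phi(\Omega)$ crosses $\sigma$, and hence $\phi(\Omega)\subseteq\cN_{C_1}(\cZ)$. By Lemma~\ref{lem:exp}, every $w\in\cZ$ positioned in $\Omega$ satisfies $\log(1+i(w,\sigma))\le C\log n$.

\medskip\noindent\textbf{Step 1: few segments are steep.} Say that $w\in\cZ$ is \emph{descending} if it is the initial term of a surgery segment in $\cZ$, with at most $n^2$ terms, whose heights are all at most $t(w)$ and whose last term has height at most $t(w)-h$. Define \emph{ascending} symmetrically. We claim that at most $ChR^2/n^4$ descending or ascending elements are positioned in $\Omega$.

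Let $w,w'$ be descending elements positioned in a tile with bottom height $t_0$. Apply $(*)$ to their segments. We get a term $v$ of one segment, of height at most $t_0+1-h$, which is positioned within distance $h/2$ of a term $v'$ of the other. By \eqref{eq:sol},
\[ |y(v)-y(v')|\le\lambda^{h+(t_0+1-h)}=\lambda^{t_0+1}. \]
Both segments stay at heights at most $t_0+1$. So, again by \eqref{eq:sol}, each of their steps changes $y$ by at most $C\lambda^{t_0}$. It follows that $|y(w)-y(w')|\le Cn^2\lambda^{t_0}$.

The descending elements of the tile thus lie in a slab with side lengths $n^6$, $Cn^2$ and $1$, and there are at most $Cn^8$ of them. The same holds for ascending elements, with $x$ in place of $y$. Summing over the tiles proves the claim.

\medskip\noindent\textbf{Step 2: most elements are regular.} Choose a constant $r_1$ such that, if $q\in\Sol$ and $w\in\cZ$ is within distance $C_1$ of $\phi(B(q,r_0))$, then $\pi(w)\in B(q,r_1)$. Let $\Omega_0$ be the $r_1$-neighbourhood of $Q$. Using Proposition~\ref{prop:backward}, partition $\cZ$ into surgery segments with $n^2$ terms, which we call \emph{blocks}. We consider only the blocks that have a term positioned in $\Omega_0$.

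The \emph{oscillation} of a segment is the difference between its largest and smallest heights. Take a subsegment of a block that meets $\Omega_0$ and has oscillation at most $h+C_2$. For large $n$, its heights lie in $[-2h,2h]$. By \eqref{eq:sol}, its $x$- and $y$-coordinates are within $Cn^2\lambda^{2h}\le R$ of $[0,R]$. So it is positioned in $\Omega$.

Call a block \emph{flat} if its oscillation is less than $h$. Flat blocks are positioned in $\Omega$, so there are at most $ChR^2/n^2$ of them.

In a block that is not flat, fix a term positioned in $\Omega_0$, and take a shortest subsegment that contains this term and has oscillation at least $h$. Its oscillation is at most $h+C_2$, so it is positioned in $\Omega$. Of its highest and lowest terms, the one that comes first is descending or ascending. By Step~1, there are therefore at most $ChR^2/n^4$ blocks that are not flat. Together they have at most $ChR^2/n^2$ terms.

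Say that $w$ is \emph{$e$-regular} if $w,\Phi(w),\dots,\Phi^n(w)$ lie in a single flat block and all belong to $K_e$. By Lemma~\ref{lem:pieces}, a flat block splits into at most $C\log n$ subsegments, each contained in some $K_e$. So all but $Cn\log n$ of its terms are regular. Altogether, at most
\[ CR^2(\log n)^2/n \]
elements of $\cZ$ positioned in $\Omega_0$ fail to be regular.

\medskip\noindent\textbf{Step 3: from regular to good.} Let $q\in Q$, and suppose that all elements of $\cZ$ positioned in $B(q,r_1)$ are regular. Let $w$ be $e$-regular and $w'$ be $e'$-regular, both positioned in this ball. Their distance is bounded by a constant $r_2$.

Apply Lemma~\ref{lem:fellow} to the segments with $n+1$ terms that start at $w$ and $w'$. One of them is contained in $\cN_{r_2}(K_e)\cap\cN_{r_2}(K_{e'})$. It is positioned in $\Omega$, so its diameter is at most $C\log n$. If $e\ne e'$, then Proposition~\ref{prop:intersection} gives $n\le C(\log n)^3$, which is false for large $n$. Hence $e=e'$. Since $\phi(B(q,r_0))\subseteq\cN_{C_1}(\cZ)$, it follows that $q$ is $e$-good.

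So every point of $Q$ that is not good is within distance $r_1$ of the position of one of the elements counted in Step~2. These points have total area at most $CR^2(\log n)^2/n$. For large $R$, this is at most $R^{2-\delta}$ with $\delta=1/(2\kappa)$.
\end{proof}

\subsection{The sphere is constant}

\begin{proposition}\label{prop:dominant}
There is $R_1$ such that for every horizontal square of side $R_1$, there is a sphere $e$ for which at least $95\%$ of the square is $e$-good.
\end{proposition}

\begin{proof}
Let $\varepsilon=1/100$. Fix an integer $m\geq 1$ with $\lambda^m\ge R_0$ and $\sum_{j\ge m}4\lambda^{-\delta j}\le\varepsilon$. Let $k>m$ be a large integer, let $R_1=\lambda^k$, and let $I=[0,R_1]$. We may assume that the square is $I\times I\times\{0\}$.

For $|t|\le k-m$, the rectangle $I\times I\times\{t\}$ has sides $\lambda^{k+t}$ and $\lambda^{k-t}$. Cover it by squares of side $\lambda^{k-|t|}$. By Proposition~\ref{prop:most}, the proportion of its points that are not good is at most $2\lambda^{-\delta(k-|t|)}$.

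Call $(x,y)\in I\times I$ \emph{clear} if $(x,y,t)$ is good for every integer $t$ with $|t|\le k-m$. By the choice of $m$, the proportion of points that are not clear is at most $\varepsilon$. If $(x,y)$ is clear, then by \eqref{eq:adjacent} all these points $(x,y,t)$ are good for the same sphere, which we denote by $e(x,y)$.

Fix $y,y'\in I$, and let $J\subseteq I$ be an interval of length at most $\lambda^{k-m}$. Let $E$ be the set of $x\in J$ such that $(x,y)$ and $(x,y')$ are both clear. At height $m-k$, the segment $J\times\{y\}$ has length at most $1$. So \eqref{eq:adjacent} shows that $e(x,y)$ takes a single value $e$ on $E$. Likewise $e(x,y')$ takes a single value $e'$ on $E$.

At height $k-m$, on the other hand, the points with coordinates $(x,y)$ and $(x,y')$ are at distance at most $\lambda^m$. Therefore
\[ \phi(E\times\{y\}\times\{k-m\})\subseteq\cN_r(K_e)\cap\cN_r(K_{e'}), \]
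where $r$ does not depend on $k$. The set on the left has diameter at most $Ck$. If $e\ne e'$, it has at most $Ck^3$ vertices by Proposition~\ref{prop:intersection}. By \eqref{eq:sol}, each vertex accounts for a set of values of $x$ of diameter at most $C\lambda^{m-k}$. So $E$ has measure at most $Ck^3\lambda^{m-k}$.

The interval $I$ is covered by at most $\lambda^m+1$ intervals $J$. Hence, for $k$ large, and for all $y,y'$, the set of $x$ such that $(x,y)$ and $(x,y')$ are clear and $e(x,y)\ne e(x,y')$ has measure at most $\varepsilon R_1$. By symmetry, the same holds with the two coordinates exchanged.

Now choose $x,x',y,y'$ independently and uniformly in $I$. With probability at least $1-5\varepsilon$, the points $(x,y)$, $(x,y')$ and $(x',y')$ are clear and have the same sphere. By Fubini's theorem, there is a clear point $(x,y)$ such that $e(x',y')=e(x,y)$ for a proportion at least $1-5\varepsilon$ of the points $(x',y')$.
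\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sol}]
For $p\in\Sol$, let $Q_p$ be the horizontal square of side $R_1$ centred at $p$, and let $e_p$ be the sphere given by Proposition~\ref{prop:dominant}. If $p'$ is close enough to $p$, then the projections of $Q_p$ and $Q_{p'}$ to the $(x,y)$-plane overlap in more than half of their common area. So some vertical line contains both an $e_p$-good point of $Q_p$ and an $e_{p'}$-good point of $Q_{p'}$. By \eqref{eq:adjacent}, $e_p=e_{p'}$.

As $\Sol$ is connected, $e_p$ is a constant $e$. Every point $p$ is within the diameter of $Q_p$ of an $e$-good point, and the theorem follows.
\end{proof}

\section{Stabilizers of nonseparating free splittings}\label{sec:vertices}

\emph{We construct a copy of $\Sol$ in $\Stab(S)$, and use its translates to show that quasi-isometries coarsely preserve the sets $K_e$.}

\medskip
Let $A=\langle a,b\rangle$. For $u,u'\in A$, let $\tau(u,u')$ be the outer class of the automorphism that fixes $A$ and sends $c$ to $u^{-1}cu'$. The map $\tau$ identifies $A\times A$ with the group $\cT$ of twists of $S$, which is normal in $\Stab(S)$; see \cite{Lev} or \cite[Section~8.1]{HW}. Define $\psi\in\Aut(F_3)$ by
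\[ \psi(a)=aba,\qquad \psi(b)=ab,\qquad \psi(c)=c. \]
Its outer class, which we also denote by $\psi$, lies in $\Stab(S)$, and $\psi\,\tau(u,u')\,\psi^{-1}=\tau(\psi u,\psi u')$.

\begin{lemma}\label{lem:model}
There is a quasi-isometric embedding $\iota:\Sol\to\Out(F_3)$, with image in $\Stab(S)$, such that $\iota(0,0,0)=1$, and
\[ \iota(x,0,0)\in\tau(A\times\{1\}),\qquad \iota(0,y,0)\in\tau(\{1\}\times A)\qquad\text{for all }x,y\in\R. \]
\end{lemma}

\begin{proof}
The word $\psi(a)$ begins and ends with $a$. So the positive words $\psi^j(a)\cdot\psi^j(a)$ converge to a bi-infinite word. It labels a line through $1$ in the Cayley tree of $A$, whose set of vertices is mapped into itself by $\psi$. Give $a$ the length $\lambda-1$ and $b$ the length $1$. Then the line is identified with $\R$, and $\psi$ acts on its vertices by multiplication by $\lambda$. Let $\alpha(x)$ be a vertex nearest to $x$.

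Writing $B=b^{-1}$, we have $\psi^{-1}(a)=Ba$ and $\psi^{-1}(B)=BBa$. The same construction applies to the words $\psi^{-j}(a)\cdot\psi^{-j}(B)$, with lengths $1$ for $a$ and $\lambda-1$ for $B$, and gives a map $\beta$.

Thus $\alpha,\beta:\R\to A$ are quasi-isometric embeddings with $\alpha(0)=\beta(0)=1$. In the word metric of $A$, the element $\psi(\alpha(x))$ is uniformly close to $\alpha(\lambda x)$, and $\psi(\beta(y))$ is uniformly close to $\beta(\lambda^{-1}y)$. For $t\in\Z$, define
\[ \iota(x,y,t)=\psi^{-t}\,\tau\big(\alpha(\lambda^tx),\beta(\lambda^{-t}y)\big), \]
and for other values of $t$ use the integer part. Then $\iota(x,y,t)\psi^{-1}$ is uniformly close to $\iota(x,y,t+1)$. It follows that $\iota$ is coarsely Lipschitz.

For the lower bound, let $|g|$ be the word length of $g\in\Out(F_3)$, and let $\|g\|$ be the largest cyclically reduced length of $g(a)$, $g(c)$, $g(ca)$ and $g(cb)$. Then $\log\|g\|\le C(1+|g|)$. Let $p,q$ have integer heights $t,t'$, and let $g=\iota(p)^{-1}\iota(q)$. As $g$ acts on $A$ by $\psi^{t-t'}$, we have $\|g\|\ge\lambda^{|t-t'|}/C$. So $|t-t'|\le C(1+|g|)$, and after moving $q$ vertically we may assume that $t=t'$.

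Now $g=\tau(u,u')$, and $p,q$ lie in a horizontal square of side $C(1+|u|_A+|u'|_A)$. The elements $u'u^{-1}$, $u'au^{-1}$ and $u'bu^{-1}$ have length at most $\|g\|$. Hence $uau^{-1}$ and $ubu^{-1}$ have length at most $2\|g\|$. One of these two has length $2|u|_A+1$. So $|u|_A\le\|g\|$ and $|u'|_A\le 2\|g\|$. Therefore $d(p,q)\le C(1+\log\|g\|)\le C(1+|g|)$.
\end{proof}

\begin{proposition}\label{prop:vertices}
For every $L$ there is $C$ with the following property. For every $L$-quasi-isometry $f$ of $K$ and every nonseparating sphere $e$, there is a nonseparating sphere $f_*e$ such that $f(K_e)\subseteq\cN_C(K_{f_*e})$.
\end{proposition}

\begin{proof}
After precomposing $f$ with an element of $\Out(F_3)$, we may assume that $e=S$. Fix $v_0\in K_S$. For $g\in\Stab(S)$, let $\phi_g(p)=f(g\,\iota(p)\,v_0)$. These maps are quasi-isometric embeddings, with constants depending only on $L$. By Theorem~\ref{thm:sol}, the image of $\phi_g$ lies in $\cN_D(K_{e_g})$ for some nonseparating sphere $e_g$, where $D$ depends only on $L$. We show that $e_g$ does not depend on $g$.

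Let $g'=g\,\tau(1,u)$. Since $\tau(1,u)$ commutes with $\iota(x,0,0)$, the maps $\phi_g$ and $\phi_{g'}$ are at bounded distance on the $x$-axis. Lemma~\ref{lem:segment} gives $e_g=e_{g'}$. Using the $y$-axis, the same holds for $g'=g\,\tau(u,1)$. So $e_g$ is constant on each coset $g\cT$. As $\iota(0,0,0)=1$, we obtain
\[ f(g\cT v_0)\subseteq\cN_D(K_{e_g}). \]

Now let $g,g'\in\Stab(S)$ be arbitrary. As $\cT$ is normal in $\Stab(S)$, the sets $g\cT v_0$ and $g'\cT v_0$ are at finite Hausdorff distance. So $\phi_g$ maps the $x$-axis into bounded neighbourhoods of both $K_{e_g}$ and $K_{e_{g'}}$. Lemma~\ref{lem:segment} again gives $e_g=e_{g'}$.

Let $f_*S$ be the common value. Then $f(\Stab(S)v_0)\subseteq\cN_D(K_{f_*S})$, and $K_S$ lies in a bounded neighbourhood of $\Stab(S)v_0$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\emph{We check the hypotheses of Proposition~\ref{prop:blueprint}, and deduce Theorem~1 and its corollary.}

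\begin{proof}[Proof of Theorem~1]
Since orbit maps are equivariant quasi-isometries, it suffices to apply Proposition~\ref{prop:blueprint} to the spine $K$, the graph $\ens$, and the sets $K_e$ with $e$ nonseparating.

The first hypothesis is Theorem~\ref{thm:ens}. The second follows from Lemma~\ref{lem:segment}, because each $K_e$ contains a quasi-isometrically embedded copy of $\Sol$ by Lemma~\ref{lem:model}. For the third, take the three spheres of a rose.

For the fourth, let $f$ be an $L$-quasi-isometry of $K$, let $\bar f$ be a quasi-inverse, and let $f_*$ and $\bar f_*$ be given by Proposition~\ref{prop:vertices}. The set $K_e$ lies in a bounded neighbourhood of $K_{\bar f_*f_*e}$, so $\bar f_*f_*e=e$. By symmetry, $f_*$ and $\bar f_*$ are inverse bijections.

Suppose that $e$ and $e'$ are rose-compatible. By Proposition~\ref{prop:intersection}, the set $K_e\cap K_{e'}$ has cubic growth. So does its image under $f$, which is contained in $\cN_C(K_{f_*e})\cap\cN_C(K_{f_*e'})$. By the same proposition, the distinct spheres $f_*e$ and $f_*e'$ are rose-compatible. The same argument applies to $\bar f_*$. Hence $f_*$ is an automorphism of $\ens$.
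\end{proof}

\begin{proof}[Proof of the Corollary]
The argument is standard; see for instance \cite{Sch}. Let $q:\Lambda\to\Out(F_3)$ be a quasi-isometry, with quasi-inverse $\bar q$. For $\gamma\in\Lambda$, the maps $f_\gamma(h)=q(\gamma\,\bar q(h))$ are quasi-isometries with uniform constants. By Theorem~1, $f_\gamma$ is uniformly close to the left translation by an element $\rho(\gamma)$. Since $f_{\gamma\gamma'}$ is at finite distance from $f_\gamma\circ f_{\gamma'}$, the uniqueness in Theorem~1 shows that $\rho$ is a homomorphism.

Evaluating at $h=1$ shows that $\rho$ is at bounded distance from $q$. So $\rho$ is a quasi-isometry. It therefore has finite kernel, and its image has finite index.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[Ali02]{Ali} E.~Alibegovi\'c. Translation lengths in $\mathrm{Out}(F_n)$. \emph{Geom. Dedicata}, 92:87--93, 2002.

\bibitem[BHS21]{BHS} J.~Behrstock, M.~Hagen, and A.~Sisto. Quasiflats in hierarchically hyperbolic spaces. \emph{Duke Math. J.}, 170:909--996, 2021.

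\bibitem[BKMM12]{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky, and L.~Mosher. Geometry and rigidity of mapping class groups. \emph{Geom. Topol.}, 16:781--888, 2012.

\bibitem[BKS16]{BKS} M.~Bestvina, B.~Kleiner, and M.~Sageev. Quasiflats in $\mathrm{CAT}(0)$ $2$-complexes. \emph{Algebr. Geom. Topol.}, 16:2663--2676, 2016.

\bibitem[Bow18]{Bow} B.H. Bowditch. Large-scale rigidity properties of the mapping class groups. \emph{Pacific J. Math.}, 293:1--73, 2018.

\bibitem[BV95]{BV95} M.R. Bridson and K.~Vogtmann. On the geometry of the automorphism group of a free group. \emph{Bull. London Math. Soc.}, 27:544--552, 1995.

\bibitem[BV00]{BV00} M.R. Bridson and K.~Vogtmann. Automorphisms of automorphism groups of free groups. \emph{J. Algebra}, 229:785--792, 2000.

\bibitem[BV01]{BV01} M.R. Bridson and K.~Vogtmann. The symmetries of outer space. \emph{Duke Math. J.}, 106:391--409, 2001.

\bibitem[BV12]{BV12} M.R. Bridson and K.~Vogtmann. The Dehn functions of $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$. \emph{Ann. Inst. Fourier}, 62:1811--1817, 2012.

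\bibitem[CV86]{CV} M.~Culler and K.~Vogtmann. Moduli of graphs and automorphisms of free groups. \emph{Invent. Math.}, 84:91--119, 1986.

\bibitem[EFW12]{EFW} A.~Eskin, D.~Fisher, and K.~Whyte. Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs. \emph{Ann. of Math.}, 176:221--260, 2012.

\bibitem[Esk98]{Esk} A.~Eskin. Quasi-isometric rigidity of nonuniform lattices in higher rank symmetric spaces. \emph{J. Amer. Math. Soc.}, 11:321--361, 1998.

\bibitem[FH07]{FH} B.~Farb and M.~Handel. Commensurations of $\mathrm{Out}(F_n)$. \emph{Publ. Math. IH\'ES}, 105:1--48, 2007.

\bibitem[Gad06]{Gad} S.~Gadgil. Embedded spheres in $S^2\times S^1\#\cdots\#S^2\times S^1$. \emph{Topology Appl.}, 153:1141--1151, 2006.

\bibitem[GH21]{GH} V.~Guirardel and C.~Horbez. Measure equivalence rigidity of $\mathrm{Out}(F_N)$. arXiv:2103.03696, 2021.

\bibitem[Ham05]{Ham} U.~Hamenst\"adt. Geometry of the mapping class groups III: Quasi-isometric rigidity. arXiv:math/0512429, 2005.

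\bibitem[Hat95]{Hat} A.~Hatcher. Homological stability for automorphism groups of free groups. \emph{Comment. Math. Helv.}, 70:39--62, 1995.

\bibitem[HOP14]{HOP} S.~Hensel, D.~Osajda, and P.~Przytycki. Realisation and dismantlability. \emph{Geom. Topol.}, 18:2079--2126, 2014.

\bibitem[HV96]{HV} A.~Hatcher and K.~Vogtmann. Isoperimetric inequalities for automorphism groups of free groups. \emph{Pacific J. Math.}, 173:425--441, 1996.

\bibitem[HW20]{HW} C.~Horbez and R.D. Wade. Commensurations of subgroups of $\mathrm{Out}(F_N)$. \emph{Trans. Amer. Math. Soc.}, 373:2699--2742, 2020. Numbering as in arXiv:1901.07433.

\bibitem[Khr90]{Khr} D.G. Khramtsov. Completeness of groups of outer automorphisms of free groups. In \emph{Group-theoretic investigations}, pages 128--143. Sverdlovsk, 1990.

\bibitem[KK05]{KK} M.~Kapovich and B.~Kleiner. Coarse Alexander duality and duality groups. \emph{J. Differential Geom.}, 69:279--352, 2005.

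\bibitem[Lev05]{Lev} G.~Levitt. Automorphisms of hyperbolic groups and graphs of groups. \emph{Geom. Dedicata}, 114:49--70, 2005.

\bibitem[Pan14]{Pan} S.~Pandit. The complex of non-separating embedded spheres. \emph{Rocky Mountain J. Math.}, 44:2029--2054, 2014.

\bibitem[Sch95]{Sch} R.E. Schwartz. The quasi-isometry classification of rank one lattices. \emph{Publ. Math. IH\'ES}, 82:133--168, 1995.

\bibitem[SS00]{SS} P.~Scott and G.A. Swarup. Splittings of groups and intersection numbers. \emph{Geom. Topol.}, 4:179--218, 2000.

\bibitem[Wig16]{Wig} D.~Wigglesworth. Distortion for abelian subgroups of $\mathrm{Out}(F_n)$. arXiv:1612.01134, 2016.

\end{thebibliography}

\end{document}
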